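\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cJ}{\mathscr J}
\newcommand{\cO}{\mathscr O}
\newcommand{\cP}{\mathscr P}
\newcommand{\PP}{\mathbf P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\FF}{\mathbf F}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
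\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Art}{\mathbf{Art}}

\title[Hyperk\"ahler varieties not liftable modulo $p^2$]{Hyperk\"ahler varieties not liftable modulo $p^2$ via de Rham cohomology of compactified Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in every odd characteristic $p$, irreducible symplectic varieties which do not lift modulo $p^2$. They are reductions of hyperk\"ahler varieties of $\mathrm{K3}^{[n]}$-type and exist whenever $p$ divides $n-1$ exactly once. Their deformations are obstructed, their Hodge--de Rham spectral sequence does not degenerate, and no smooth projective variety stably birational to one of them lifts modulo $p^2$. The examples come from an exact criterion: the compactified Jacobian of a primitive, nef and big linear system $|L|$ on a K3 surface lifts modulo $p^2$ if and only if the class of $L$ in $H^1(\Omega^1)$ is non-zero.
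\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with what remains of the classical unobstructedness theorems in characteristic $p>0$. Over the complex numbers, Fano manifolds and projective manifolds with trivial canonical bundle have smooth deformation spaces. The arithmetic analogue would say that such varieties lift over the Witt vectors, and in particular over the Witt vectors of length two (\emph{mod $p^2$}). By Deligne and Illusie \cite{DI}, the latter already has strong cohomological consequences.

For Fano varieties the analogue is false: Zdanowicz \cite{Zda} proved that Totaro's counterexamples to Kodaira vanishing lift to no ring in which $p \neq 0$. For trivial canonical bundle, the Beauville--Bogomolov decomposition suggests three classes to examine. Abelian varieties are unobstructed. Calabi--Yau varieties need not lift, by \cite{Hir,Sch,Eke,AZ}. In the third class, that of hyperk\"ahler varieties, the two-dimensional members are K3 surfaces, and these are unobstructed \cite{Del}. Our goal is to show that in higher dimension hyperk\"ahler varieties need not lift mod $p^2$.

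We start with the criterion on which everything rests. Let $k$ be an algebraically closed field of characteristic $p>2$. Let $S$ be a K3 surface over $k$, and let $L$ be a primitive nef line bundle on $S$ with $L^2 = 2g-2>0$. The Jacobians of the smooth curves in $|L|$ are compactified by a moduli space $M$ of stable sheaves on $S$, studied by Mukai \cite{Muk} and Beauville \cite{Bea}. It is a smooth projective variety of dimension $2g$; the stability condition is specified in \S\ref{ss:moduli}.

\begin{thm}\label{thm:criterion}
The following conditions are equivalent:
\begin{enumerate}[i)]
\item the class of $L$ in $H^1(S,\Omega^1_S)$ is non-zero,
\item $M$ lifts formally over $W(k)$,
\item $M$ lifts mod $p^2$,
\item the edge map $H^2_{\dR}(M) \to H^2(M,\cO_M)$ is surjective.
\end{enumerate}
\end{thm}

\noindent Ogus \cite{Ogu} discovered that condition i) can fail on the superspecial K3 surface, and that the pair $(S,L)$ then does not lift mod $p^2$. This does not by itself decide the question for $M$, since even in characteristic zero most deformations of $M$ are not induced by deformations of $(S,L)$. We therefore work on $M$ directly. Fix a pencil in $|L|$ with a base point $x_0$, and consider the two rational maps $S \dashrightarrow M$ given by $x \mapsto \pm(x-x_0)$. They send the curve class $L$ to the same class in de Rham homology, but they act by opposite signs on a certain element of $H^2(M,\cO_M)$. When i) fails, the de Rham class of $L$ is a $2$-form, and these two facts contradict iv).

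\subsection{Applications -- deformation theory of hyperk\"ahler varieties}

Following Fu and Li \cite{FL}, we call a smooth projective variety $X$ \emph{irreducible symplectic} if its \'etale fundamental group is trivial and $H^0(X,\Omega^2_X)$ is spanned by a closed, nowhere degenerate form. This definition alone admits degenerate cases. In characteristic two it is satisfied by supersingular Enriques surfaces \cite{Sri}, which do not lift over $W(k)$ \cite{Lie} but are not reductions of hyperk\"ahler varieties. Our examples are irreducible symplectic and are also such reductions.

\begin{thm}\label{thm:main}
Let $n>1$ be an integer such that $n-1$ is divisible by $p$ but not by $p^2$. There exists a unirational irreducible symplectic variety $M$ of dimension $2n$ over $k$ with the following properties:
\begin{enumerate}[i)]
\item $M$ is the special fibre of a smooth projective scheme over a finite extension of $W(k)$ whose geometric generic fibre is a hyperk\"ahler variety of $\mathrm{K3}^{[n]}$-type,
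\item $M$ does not lift mod $p^2$, and its Hodge--de Rham spectral sequence does not degenerate at $E_1$,
\item $M$ lifts formally over a complete discrete valuation ring $R$ of characteristic zero with residue field $k$ if and only if $R$ is ramified,
\item the deformations of $M$ are obstructed, already over Artinian $k$-algebras.
\end{enumerate}
\end{thm}

\noindent Thus the Bogomolov--Tian--Todorov theorem fails for hyperk\"ahler varieties in every odd characteristic, in dimension $2p+2$. We know of no earlier reduction of a hyperk\"ahler variety which is obstructed or does not lift mod $p^2$.

Previous work goes in the positive direction. Charles \cite{Cha} and Yang \cite{Yan} study varieties of $\mathrm{K3}^{[n]}$-type by lifting them, when $p$ is large with respect to $n$. Brantner and Taelman \cite{BT} prove that a variety with trivial canonical bundle is unobstructed if its Hodge--de Rham spectral sequence degenerates and its crystalline cohomology is torsion-free. Zou \cite{Zou} proves unobstructedness, for $p>n$, of deformations of $S^{[n]}$ along which the Hodge numbers are constant. Theorem~\ref{thm:main} shows that such statements cannot hold for hyperk\"ahler varieties without some hypothesis.

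Our result has two limitations. By i), the examples are not arithmetically rigid in the sense of \cite{Zda}, and we do not decide whether every irreducible symplectic variety lifts to characteristic zero over a ramified base. Moreover, the sign argument gives nothing for $p=2$.

\subsection{Birational models}

Liftability is not a birational invariant of smooth projective varieties \cite{LS}. Condition iv) of Theorem~\ref{thm:criterion}, on the other hand, behaves well under correspondences. Consequently the failure of liftability cannot be repaired by changing the model.

\begin{thm}\label{thm:birational}
In the setting of Theorem~\ref{thm:criterion}, assume that the class of $L$ in $H^1(S,\Omega^1_S)$ vanishes. Let $Y$ be a smooth projective variety, $U \subset Y$ an open subset, and $\varphi \colon U \to M$ a morphism whose generic fibre has a closed point of degree prime to $p$. Then $Y$ does not lift mod $p^2$. In particular, no smooth projective variety stably birational to $M$ lifts mod $p^2$.
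\end{thm}

\noindent This applies to the varieties of Theorem~\ref{thm:main}, and distinguishes them from the examples of \cite{Zda}, which are rational. It also complements a theorem of Fu and Li \cite{FL}, by which moduli spaces of sheaves of positive rank on a supersingular K3 surface are birational to Hilbert schemes of points, provided that the Mukai vector is coprime to $p$. Our Mukai vectors are not coprime to $p$. Since Hilbert schemes of K3 surfaces lift, our moduli spaces are not even stably birational to any of them.

\subsection{Structure of the paper}

In \S\ref{sec:prelim} we collect facts on de Rham cohomology, correspondences and K3 surfaces. In \S\ref{sec:jacobians} we introduce the compactified Jacobians and find suitable pencils of curves. Theorem~\ref{thm:criterion} is proved in \S\ref{sec:derham}, Theorem~\ref{thm:main} in \S\ref{sec:examples}, and Theorem~\ref{thm:birational} in \S\ref{sec:birational}.

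\subsection{Notation}

The field $k$ is algebraically closed of characteristic $p>2$, and $W = W(k)$. We write $\Art_W$ for the category of Artinian local $W$-algebras with residue field $k$. Varieties are irreducible. The Hodge filtration is denoted by $F^\bullet$. For a smooth projective variety $X$ of dimension $N$, we write $\int_X$ for the trace map on $H^N(X,\Omega^N_X) = H^{2N}_{\dR}(X)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{De Rham cohomology}

Let $X$ be a smooth projective variety. We say that a class in $H^2(X,\cO_X)$ is \emph{de Rham} if it lies in the image of the edge map $H^2_{\dR}(X) \to H^2(X,\cO_X)$.

\begin{prop}[{\cite[Corollaire 2.4]{DI}}]\label{prop:DI}
If $X$ lifts mod $p^2$, then its Hodge--de Rham spectral sequence satisfies $E_1^{ij} = E_\infty^{ij}$ for $i+j<p$. In particular, as $p>2$, every class in $H^2(X,\cO_X)$ is de Rham.
\end{prop}

\noindent No bound on $\dim X$ is needed here. Given $y \in H^2_{\dR}(X)$ and a morphism $h \colon D \to X$ from a smooth projective curve, we call $\int_D h^*y \in k$ the \emph{degree} of $y$ along $h$. If $X$ is a surface and $h$ is an embedding, the degree equals $\int_X y \cup c_1(\cO_X(D))$.

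\begin{lemma}\label{lem:constant}
Let $V$ be a variety, $\cP \to V$ a $\PP^1$-bundle and $s \colon \cP \to X$ a morphism. For every $y \in H^2_{\dR}(X)$, the degree of $y$ along $s_{|\cP_t}$ does not depend on $t \in V(k)$.
\end{lemma}
\begin{proof}
Any two points of $V$ lie on an irreducible curve, so we may assume that $V$ is a smooth curve. Let $\bar V$ be its smooth compactification. Choose a smooth projective surface $\Sigma \supset \cP$ to which both $s$ and the projection to $\bar V$ extend. The fibre of $\Sigma \to \bar V$ over $t \in V(k)$ is $\cP_t$. Its class in $H^2_{\dR}(\Sigma)$ is the pullback of the class of a point in $H^2_{\dR}(\bar V)$, which is independent of $t$.
\end{proof}

\subsection{Correspondences}

Let $X$ and $B$ be smooth projective varieties, and put $N = \dim X$. A cycle $\alpha \in \CH^N(X \times B)$ has a class $\cl(\alpha) \in H^N(X \times B,\Omega^N_{X\times B})$ and defines a map
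\[
\alpha_* \colon H^2(X,\cO_X) \to H^2(B,\cO_B), \qquad u \mapsto \pr_{B*}\bigl(\pr_X^*u \cup \cl(\alpha)\bigr).
\]

\begin{prop}\label{prop:corr}
The maps $\alpha_*$ have the following properties.
\begin{enumerate}[a)]
\item They are compatible with composition of correspondences, and the transposed graph of a morphism $h \colon B \to X$ acts as $h^*$.
\item The map $\alpha_*$ depends only on the restriction of $\alpha$ to $\CH_0(X_{k(B)})$.
\item The map $\alpha_*$ sends de Rham classes to de Rham classes.
\end{enumerate}
\end{prop}
\begin{proof}
Part a) is due to Chatzistamatiou and R\"ulling \cite[\S 3.1]{CR}. They also prove that a cycle which does not dominate $B$ acts as zero on the cohomology of the structure sheaf \cite[Proposition 3.2.2]{CR}. Together with the localization sequence for Chow groups, this gives b).

For c), let $\alpha$ be the class of a subvariety $Z$. Then $\cl(\alpha)$ comes from a class in $H^N_Z(\Omega^N)$, given at the generic point of $Z$, up to sign, by the symbol of $dt_1/t_1 \wedge \dots \wedge dt_N/t_N$ for local parameters $t_i$. For reasons of depth, $H^i_Z(\Omega^j) = 0$ for $i<N$, and $H^N_Z(\Omega^j)$ injects into the corresponding group at the generic point of $Z$. The class is therefore killed by $d$, and it lifts to $H^{2N}_Z(\Omega^{\geq N})$. Let $z \in H^{2N}(X\times B,\Omega^{\geq N})$ be the image of the lift.

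The filtered K\"unneth isomorphism and $\int_X$ give a map $R\Gamma_{\dR}(X \times B) \to R\Gamma_{\dR}(B)[-2N]$. It carries $F^{N+j}$ to $F^j$ and induces $\pr_{B*}$ on graded pieces. If $y \in H^2_{\dR}(X)$ lifts $u$, then this map sends $\pr_X^*y \cup z$ to a lift of $\alpha_*u$.
\end{proof}

\subsection{K3 surfaces}\label{ss:K3}

Let $S$ be a K3 surface over $k$. We use the following facts from \cite{Del} and \cite[\S 1]{Ogu}. The Hodge--de Rham spectral sequence of $S$ degenerates. The subspace $F^1 \subset H^2_{\dR}(S)$ is a hyperplane, and its orthogonal complement is the line $F^2 = H^0(S,\Omega^2_S)$. The Chern class map $c_1 \colon \Pic(S)/p \to H^2_{\dR}(S)$ is injective with image in $F^1$.

\begin{defin}
A line bundle $L$ on $S$ is \emph{special} if it is primitive and nef, $L^2>0$, and the class of $L$ in $H^1(S,\Omega^1_S)$ is zero.
\end{defin}

\noindent By the above, a special line bundle satisfies
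\begin{equation}\label{eq:special}
c_1(L) = [\omega] \ \text{ for a non-zero } \omega \in H^0(S,\Omega^2_S), \qquad L \cdot D \equiv 0 \bmod p \ \text{ for all } D \in \Pic(S).
\end{equation}
We shall need two results on lifting line bundles, and one on projective models.

\begin{prop}\label{prop:K3lift}
\begin{enumerate}[a)]
\item \cite[Proposition 2.2]{Ogu} If $L$ is special, the versal deformation ring of $(S,L)$ is isomorphic to $W[[x_1,\dots,x_{10},y_1,\dots,y_{10}]]/(\sum x_iy_i - p)$.
\item \cite[Proposition A.1]{LO} Given at most ten line bundles on $S$, one of them ample, there is a projective lifting of $S$ over a discrete valuation ring finite and flat over $W$ to which they all extend.
\end{enumerate}
\end{prop}

\begin{prop}[\cite{SD}]\label{prop:SD}
Let $L$ be a primitive nef line bundle with $L^2 = 2g-2 \geq 4$. Assume that there is no class $E$ with $E^2=0$ and $E \cdot L \in \{1,2\}$. Then $|L|$ is base point free of dimension $g$ and defines a birational morphism onto a normal surface $\bar S \subset \PP^g$. This morphism contracts exactly the curves orthogonal to $L$, and maps their complement $S^\circ$ isomorphically onto the smooth locus of $\bar S$.
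\end{prop}

\noindent By \eqref{eq:special} and $p \geq 3$, every special line bundle satisfies these hypotheses.

\section{Compactified Jacobians on K3 surfaces}\label{sec:jacobians}

In this section, $L$ is a primitive nef line bundle on a K3 surface $S$, and $L^2 = 2g-2>0$.

\subsection{The moduli space}\label{ss:moduli}

There are only finitely many decompositions $L = A+B$ in $\Pic(S)$ with $A$ and $B$ effective and non-zero. We fix an ample line bundle $H$ such that, for each of them,
\begin{align}
H \cdot \bigl(\chi L - (1-g)A\bigr) &\neq 0 && \text{for all integers $\chi$ with $|\chi| \leq g-1$}, \label{eq:generic}\\
L^2\,(H \cdot B) &< 2\,(H \cdot L) && \text{if } L \cdot B = 0. \label{eq:near}
\end{align}
Such an $H$ exists. Indeed, \eqref{eq:near} holds on the open cone of ample classes close to the ray of $L$. Condition \eqref{eq:generic} removes finitely many hyperplanes, because $g>1$ and $A$ is not proportional to the primitive class $L$.

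Let $M$ be the moduli space of $H$-semistable sheaves $\cF$ on $S$ of pure dimension one with $\det \cF = L$ and $\chi(\cF) = 1-g$. It is a projective scheme \cite{Lan}. By \eqref{eq:generic}, all these sheaves are stable, so universal sheaves exist \'etale locally on $M$. The next statement is well known (cf.\ \cite{Cha,FL}).

\begin{prop}\label{prop:moduli}
\begin{enumerate}[a)]
\item If $(S,L)$ lifts over $\Lambda \in \Art_W$, then so does $M$, compatibly with base change.
\item The scheme $M$ is a smooth, simply connected variety of dimension $2g$ with a nowhere degenerate $2$-form. It has a smooth projective lifting over a finite extension of $W$ whose geometric generic fibre is hyperk\"ahler of $\mathrm{K3}^{[g]}$-type.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(S_\Lambda,L_\Lambda)$ be a lifting. It is projective, since some $p$-power of $H$ lifts. Simple sheaves on $S_\Lambda/\Lambda$ are parametrized by an algebraic space \cite[Theorem 7.4]{AK}, whose special fibre contains $M$ as an open subspace. Let $M_\Lambda$ be the corresponding open subspace. It is a nilpotent thickening of $M$, and hence a scheme.

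We show that $M_\Lambda$ is smooth over $\Lambda$ by Mukai's argument. The obstruction to extending a deformation of $\cF$ along a small extension of $\Lambda$-algebras lies in $\Ext^2(\cF,\cF)$, and its trace is the obstruction to extending the determinant \cite[\S 4.5]{HL}. As $H^1(S,\cO_S)=0$, the determinant is the pullback of $L_\Lambda$, so it extends. The trace $\Ext^2(\cF,\cF) \to H^2(S,\cO_S)$ is bijective, being dual to $k \to \End(\cF)$. So the obstruction vanishes, which proves a).

For b), lift $(S,L,H)$ over a discrete valuation ring $R$ by Proposition~\ref{prop:K3lift} b). The relative moduli space is projective over $R$ \cite{Lan}. Condition \eqref{eq:generic} also holds on the geometric generic fibre, since effective divisors specialize. Thus the relative moduli space parametrizes only stable sheaves, has special fibre $M$, and is smooth over $R$ by the argument above. The Mukai vector $(0,L,1-g)$ is primitive of square $2g-2$, and the polarization is generic. By Yoshioka's theorem \cite{Yos1,Yos2}, the geometric generic fibre is therefore a hyperk\"ahler variety of $\mathrm{K3}^{[g]}$-type. It follows that $M$ is connected of dimension $2g$. It is simply connected because specialization of fundamental groups is surjective \cite[Expos\'e X]{SGA1}.

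Finally, the trace pairing on the tangent spaces $\Ext^1(\cF,\cF)$ is perfect and skew-symmetric \cite{Muk}. As $p \neq 2$, it defines a nowhere degenerate $2$-form.
\end{proof}

\noindent The sheaves supported on smooth irreducible members of $|L|$ form an open subset $\cJ \subset M$, which is the relative Jacobian of that family of curves.

\subsection{Pencils in a special linear system}\label{ss:pencils}

Assume now that $L$ is special, and keep the notation of Proposition~\ref{prop:SD}. We call $C \in |L|$ \emph{good} if $C = C_0 + C_1$, where $C_0$ is an integral curve and $C_1$ is an effective divisor, possibly zero, with $L \cdot C_1 = 0$. Note that then $C \cap S^\circ \subset C_0 \setminus C_1$.

\begin{lemma}\label{lem:codim}
The curves which are not good form a closed subset of codimension at least two in $|L|$.
\end{lemma}
\begin{proof}
This subset is the union of the images of $|A| \times |B|$ over the finitely many decompositions $L = A+B$ with $L \cdot A>0$ and $L \cdot B>0$. Let $C$ be a general hyperplane section of $\bar S$. It is a smooth canonically embedded curve of genus $g$, so it is not hyperelliptic. Since $H^0(S,-A) = H^0(S,-B)=0$, the sections of $A$ and $B$ restrict injectively to $C$. The bundles $A_{|C}$ and $B_{|C}$ have positive degrees, and their product is $\omega_C$. The strict form of Clifford's theorem gives
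\[
\dim |A| + \dim |B| < \tfrac12 (L \cdot A) + \tfrac12 (L \cdot B) = g-1.
\]
As $\dim |L| = g$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $C$ be a good curve, and let $\cF$ be a line bundle on $C$ of degree zero on every component. Then $\cF$ is $H$-stable, and so defines a point of $M$.
\end{lemma}
\begin{proof}
The proper non-zero quotients of $\cF$ of pure dimension one are the restrictions $\cF_{|A}$ to divisors $0<A<C$. We have $\chi(\cF_{|A}) = -A^2/2$ and $\chi(\cF) = -L^2/2$, so we must check that
\[
A^2\,(H \cdot L) < L^2\,(H \cdot A).
\]
If $A$ does not contain $C_0$, then $L \cdot A=0$, and $A^2<0$ by the Hodge index theorem. Otherwise $B = C-A$ satisfies $L \cdot B=0$, so $B^2 \leq -2$ and $A^2 = L^2+B^2$. The inequality becomes $L^2(H \cdot B) < -B^2 (H \cdot L)$, which follows from \eqref{eq:near}.
\end{proof}

We call a pencil $\ell \subset |L|$ \emph{good} if all its members are good, one of them is smooth and irreducible, and its base scheme consists of $2g-2$ reduced points. These conditions are open. By Lemma~\ref{lem:codim} and Bertini's theorem on $\bar S$, a general pencil is good.

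A smooth irreducible member of $|L|$ is disjoint from the curves orthogonal to $L$, so the base points of a good pencil lie in $S^\circ$. As the base scheme is reduced, every member is smooth at these points. By Lemma~\ref{lem:stable}, two base points $x,x'$ therefore define a morphism
\[
s_{x,x'} \colon \ell \to M, \qquad C \mapsto \cO_C(x-x').
\]

\begin{lemma}\label{lem:swap}
Let $x$ and $x'$ be base points of a good pencil $\ell$. Every $y \in H^2_{\dR}(M)$ has the same degree along $s_{x,x'}$ and along $s_{x',x}$.
\end{lemma}
\begin{proof}
We may assume that $x \neq x'$. Two distinct points of $S^\circ$ impose independent conditions on $|L|$. Hence the triples consisting of two distinct points of $S^\circ$ and a pencil of curves through both form a Grassmann bundle over the complement of the diagonal in $S^\circ \times S^\circ$. Let $V$ be the open subset where the pencil is good. It is irreducible and contains both $(x,x',\ell)$ and $(x',x,\ell)$. The maps $s_{x,x'}$ are the restrictions of a single morphism from the tautological $\PP^1$-bundle over $V$ to $M$. We conclude by Lemma~\ref{lem:constant}.
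\end{proof}

\section{De Rham cohomology of compactified Jacobians}\label{sec:derham}

We now show that, for special $L$, some class in $H^2(M,\cO_M)$ is not de Rham.

\subsection{Two maps from a surface}\label{ss:twomaps}

Let $L$ be special, and fix a good pencil $\ell$ with base points $x_0,\dots,x_{2g-3}$. The surface
\[
T_0 = \{(x,C) \in S \times \ell \ :\ x \in C\}
\]
is the blow-up of $S$ at these points, with exceptional curves $E_j = \{x_j\} \times \ell$. Let $T^\circ \subset T_0$ be the open subset where $x \in S^\circ$ and $C$ is smooth at $x$. It contains all the curves $E_j$, as well as the fibre $D \subset T_0$ over a smooth irreducible member of $\ell$. By Lemma~\ref{lem:stable}, we have two morphisms
\[
f_\pm \colon T^\circ \to M, \qquad (x,C) \mapsto \cO_C\bigl(\pm(x-x_0)\bigr).
\]
After blowing up points outside $T^\circ$, we obtain a smooth projective surface $T \supset T^\circ$ to which both extend. Let $\rho \colon T \to S$ be the projection. By construction,
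\begin{equation}\label{eq:pullback}
\rho^*L \simeq \cO_T\Bigl(D + \sum_j E_j\Bigr).
\end{equation}

\begin{prop}\label{prop:even}
For every $y \in H^2_{\dR}(M)$ we have
\[
\int_T f_+^*y \cup \rho^*c_1(L) = \int_T f_-^*y \cup \rho^*c_1(L).
\]
\end{prop}
\begin{proof}
By \eqref{eq:pullback}, it suffices to compare the degrees of $y$ along the restrictions of $f_+$ and $f_-$ to $D$ and to each $E_j$. On $E_j$ these restrictions are $s_{x_j,x_0}$ and $s_{x_0,x_j}$, and Lemma~\ref{lem:swap} applies. On $D$ both maps factor through the Jacobian $J \subset M$ of $D$, and they differ by the automorphism $[-1]$ of $J$. This automorphism acts trivially on $H^2_{\dR}(J) = \bigwedge^2 H^1_{\dR}(J)$.
\end{proof}

\subsection{The Mukai class}

Fix a non-zero element $u \in H^2(S,\cO_S)$. As in the classical construction of Mukai, we transport $u$ to $M$ by means of a universal sheaf. Such a sheaf need not exist on $S \times M$, so we pass to a Brauer--Severi scheme.

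For $m \gg 0$, let $\pi \colon P \to M$ be the Brauer--Severi scheme whose fibre at $[\cF]$ is the space of lines in $H^0(S,\cF \otimes H^m)$. It is a smooth projective variety. The local universal sheaves, twisted by the local tautological bundles $\cO(1)$, glue to a flat family $\cE$ on $S \times P$ with classifying map $\pi$. Since $R\pi_*\cO_P = \cO_M$, there is a unique class $\eta \in H^2(M,\cO_M)$ such that
\[
\pi^*\eta = -c_2(\cE)_*\,u, \qquad \text{where } c_2(\cE) \in \CH^2(S \times P).
\]

\begin{prop}\label{prop:odd}
We have $f_\pm^*\eta = \pm\rho^*u$ in $H^2(T,\cO_T)$.
\end{prop}
\begin{proof}
Fix a sign and put $B = T \times_{f_\pm,M} P$, with projections $b \colon B \to T$ and $h \colon B \to P$. As $b$ is a Brauer--Severi scheme, $B$ is a smooth projective variety and $b^*$ is injective on $H^2(T,\cO_T)$. By Proposition~\ref{prop:corr} a),
\[
b^*f_\pm^*\eta = h^*\pi^*\eta = -c_2\bigl((1 \times h)^*\cE\bigr)_*\,u.
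\]
By Proposition~\ref{prop:corr} b), it is enough to compute this Chern class on $S_K$, where $K = k(B)$.

Let $(x,C)$ be the $K$-point of $T^\circ$ given by $b$. The restriction of $(1\times h)^*\cE$ to $S_K$ and the sheaf $\cO_C(\pm(x-x_0))$ are geometrically stable and define the same point of $M$, so they are isomorphic. Their class in the Grothendieck group of $S_K$ is
\[
[\cO] - [L^{-1}] \pm \bigl([\cO_x] - [\cO_{x_0}]\bigr).
\]
The structure sheaf of a rational point $x$ has total Chern class $1-[x]$. Hence
\[
-c_2 = -c_1(L)^2 \pm \bigl([x] - [x_0]\bigr) \quad \text{in } \CH_0(S_K).
\]
The cycles $c_1(L)^2$ and $[x_0]$ are combinations of graphs of constant maps $B \to S$, so they annihilate $u$. The cycle $[x]$ is the restriction of the graph of $\rho \circ b$. Thus $b^*f_\pm^*\eta = \pm b^*\rho^*u$, as required.
\end{proof}

\subsection{Proof of the criterion}

\begin{thm}\label{thm:notdeRham}
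If $L$ is special, then the class $\eta \in H^2(M,\cO_M)$ is not de Rham.
\end{thm}
\begin{proof}
Suppose that $y \in H^2_{\dR}(M)$ maps to $\eta$. By \eqref{eq:special}, the class $\rho^*c_1(L)$ is represented by the $2$-form $\rho^*\omega$. The cup product of a class in $H^2_{\dR}(T)$ with a $2$-form is the Serre duality pairing of its image in $H^2(T,\cO_T)$ with that form. So Proposition~\ref{prop:odd} yields
\[
\int_T f_\pm^*y \cup \rho^*c_1(L) = \int_T f_\pm^*\eta \cup \rho^*\omega = \pm\int_S u \cup \omega.
\]
By Proposition~\ref{prop:even}, we obtain $2\int_S u \cup \omega = 0$. Since $p \neq 2$ and both $u$ and $\omega$ are non-zero, this contradicts Serre duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Assume i). Since $T_S \simeq \Omega^1_S$, Serre duality shows that cup product with the class of $L$ is a surjection $H^1(S,T_S) \to H^2(S,\cO_S)$. Given a lifting of $(S,L)$ over $W/p^m$, we can extend the surface over $W/p^{m+1}$ because $H^2(S,T_S)=0$. We can then modify the extension by an element of $H^1(S,T_S)$ so that the obstruction to extending $L$ vanishes. Hence $(S,L)$ lifts formally over $W$, and Proposition~\ref{prop:moduli} a) gives ii).

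Clearly ii) implies iii), and iii) implies iv) by Proposition~\ref{prop:DI}. If i) fails, then $L$ is special, and iv) fails by Theorem~\ref{thm:notdeRham}.
\end{proof}

\section{Hyperk\"ahler varieties from the superspecial K3 surface}\label{sec:examples}

To deduce Theorem~\ref{thm:main}, we need special line bundles of prescribed degree. We also have to compute the $2$-forms on $M$, because Hodge numbers may jump under specialization.

\subsection{Existence of special line bundles}

Let $S$ be the Kummer surface of the square of a supersingular elliptic curve. It is unirational \cite{Shi}. It is also supersingular of Artin invariant one \cite{Ogu}, which means that $N = \Pic(S)$ is an even lattice of signature $(1,21)$ with $N^\vee/N \simeq (\ZZ/p)^2$.

\begin{lemma}\label{lem:existence}
For every positive integer $m$ prime to $p$, there is a special line bundle $L$ on $S$ with $L^2 = 2pm$.
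\end{lemma}
\begin{proof}
An even indefinite lattice splits off a hyperbolic plane if its rank exceeds the number of generators of its discriminant group by at least three \cite[Corollary 1.13.5]{Nik}. So we can write $N = \langle e,e' \rangle \oplus N'$, where $e^2=e'^2=0$ and $e \cdot e'=1$.

For $w \in N'^\vee$, the vector $pw$ lies in $N'$, and its square is even and divisible by $p$. Write $(pw)^2 = 2p\,q(w)$. The reduction of $q$ is a non-degenerate quadratic form on $N'^\vee/N' \simeq \FF_p^2$, so it represents every non-zero element of $\FF_p$. Choose $w$ and $t \in \ZZ$ such that $m = q(w)+pt$, and set
\[
L = pw + p(e+te').
\]
Then $L^2 = 2pm$ and $L \cdot N \subset p\ZZ$. The class $L$ is not divisible by $p$ because $p^2 \nmid L^2$, and it is not divisible by any other prime because $L \cdot e' = p$. After a change of sign and reflections in $(-2)$-curves, which preserve these properties, $L$ is nef.

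It remains to see that $c_1(L) \in F^2$. The lattice $H^2_{\mathrm{cris}}(S/W)$ is unimodular and reduces to $H^2_{\dR}(S)$. Its sublattice $N \otimes W$ has discriminant of valuation two, and hence colength one. So $c_1(N)$ spans a hyperplane in $H^2_{\dR}(S)$, which must be $F^1$. As $L \cdot N \subset p\ZZ$, we get $c_1(L) \in (F^1)^\perp = F^2$.
\end{proof}

\subsection{Differential forms}

\begin{prop}\label{prop:forms}
Let $L$ be a special line bundle on a K3 surface $S$. There is a dominant, generically \'etale rational map $S^g \dashrightarrow M$. The space $H^0(M,\Omega^2_M)$ is one-dimensional and consists of closed forms.
\end{prop}
\begin{proof}
Choose integers $a_1,\dots,a_g$ prime to $p$ with sum zero. This is possible with $a_i \in \{\pm1,\pm2\}$. Let $V \subset S^g$ be the non-empty open set of tuples $(x_1,\dots,x_g)$ which impose independent conditions on $|L|$, and for which the unique curve $C \in |L|$ through them is smooth and irreducible. It is also an open subset of the $g$-fold fibre power of the universal curve over $|L|$. Consider the morphism over $|L|$
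\[
\psi \colon V \to \cJ \subset M, \qquad (x_1,\dots,x_g) \mapsto \cO_C\Bigl(\sum a_ix_i\Bigr).
\]
For $x \in C$, let $\lambda(x) \subset H^1(C,\cO_C) = H^0(C,\omega_C)^\vee$ be the line given by evaluation at $x$. Since $a_i$ is invertible in $k$, the differential of $\psi$ maps the tangent line to $C$ at $x_i$ onto $\lambda(x_i)$. These $g$ lines are independent, because $H^0(S,L) \to H^0(C,\omega_C)$ is surjective. So $\psi$ is \'etale.

Let $\beta$ be a $2$-form on $M$. Since $M$ is proper, $\psi$ extends over the points of codimension one, and so $\psi^*\beta$ extends to $S^g$. As $H^0(S,\Omega^1_S)=0$, the K\"unneth formula gives
\[
\psi^*\beta = \sum_i c_i \pr_i^*\omega, \qquad c_i \in k.
\]
In particular, $\beta$ is closed. We claim that $c_1=0$ forces $\beta=0$. Together with Proposition~\ref{prop:moduli} b), this proves that $h^0(M,\Omega^2_M)=1$.

Fix a smooth irreducible $C \in |L|$, with Jacobian $J \subset M$. The form $\psi^*\beta$ restricts to zero on $C^g$, so $\beta$ restricts to zero on $J$. Contraction with $\beta$ therefore maps the tangent bundle of $J$ to its conormal bundle. Both bundles are trivial and $J$ is proper, so this is a constant linear map
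\[
b \colon H^1(C,\cO_C) \to T^\vee_{[C]}|L|.
\]
At a point of $V \cap C^g$, the tangent line to $C$ at $x_i$ lies in the kernel of $\psi^*\beta$ if and only if $c_i=0$. In other words, $b(\lambda(x_i))=0$ if and only if $c_i=0$. If $c_1=0$, then $b$ kills $\lambda(x)$ for a general $x \in C$. These lines span $H^1(C,\cO_C)$, so $b=0$. Hence all $c_i$ vanish, and $\beta=0$.
\end{proof}

\subsection{Deformation theory}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $n-1 = pm$, take $S$ and $L$ as in Lemma~\ref{lem:existence}, and let $M$ be the compactified Jacobian. Here $g=n$. By Propositions~\ref{prop:moduli} and~\ref{prop:forms}, the variety $M$ is irreducible symplectic and satisfies i). It is unirational because $S^g$ is. Property ii) follows from Theorem~\ref{thm:criterion}.

For iii), an unramified $R$ is isomorphic to $W$ and is excluded by ii). If $R$ is ramified, write $p = ab$ with $a$ and $b$ in the maximal ideal. In Proposition~\ref{prop:K3lift} a), send $x_1$ to $a$, $y_1$ to $b$, and the other variables to zero. This gives a formal lifting of $(S,L)$ over $R$, and hence one of $M$ by Proposition~\ref{prop:moduli} a).

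For iv), let $\Lambda$ be a hull of the deformation functor of $M$ on $\Art_W$. If the deformations over $k$-algebras were unobstructed, we would have $\Lambda/p\Lambda \simeq k[[t_1,\dots,t_r]]$. Lifting the variables, we could write $\Lambda \simeq W[[t_1,\dots,t_r]]/pI$ for some ideal $I$. By i), we have $p \neq 0$ in $\Lambda$, so $I \subset (p,t_1,\dots,t_r)$. But then $t_i \mapsto 0$ defines a homomorphism $\Lambda \to W/p^2$, contrary to ii).
\end{proof}

\section{Non-liftability of birational models}\label{sec:birational}

\begin{proof}[Proof of Theorem~\ref{thm:birational}]
Put $K = k(M)$, and let $z \in U_K$ be a closed point of the generic fibre of $\varphi$, of degree $d$ prime to $p$. Let $Z \subset Y \times M$ be the closure of $z$, and let $\Gamma \subset M \times Y$ be the closure of the transposed graph of $\varphi$. These cycles have codimension $\dim Y$ and $\dim M$ respectively, so they define maps
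\[
H^2(M,\cO_M) \xrightarrow{\ \Gamma_*\ } H^2(Y,\cO_Y) \xrightarrow{\ Z_*\ } H^2(M,\cO_M).
\]
Since $z$ lies in the locus where $\varphi$ is a morphism, the restriction of $Z \circ \Gamma$ to $\CH_0(M_K)$ is $\varphi_*[z]$. This is $d$ times the restriction of the diagonal. By Proposition~\ref{prop:corr} a) and b), we get $Z_*\Gamma_*\eta = d\eta$.

If $Y$ lifted mod $p^2$, then $\Gamma_*\eta$ would be de Rham by Proposition~\ref{prop:DI}. By Proposition~\ref{prop:corr} c), so would be $d\eta$, which contradicts Theorem~\ref{thm:notdeRham}.

Finally, suppose that $Y \times \PP^a$ is birational to $M \times \PP^b$. A non-empty open subset of $\PP^b_K$ has a rational point, so by the above $Y \times \PP^a$ does not lift mod $p^2$. Hence neither does $Y$.
\end{proof}

\begin{example}
The choices of polarization and degree in \S\ref{ss:moduli} can be relaxed. Take $L$ as in Lemma~\ref{lem:existence}, so that $2g-2=2pm$, and let $\cJ^{pr}$ be the relative Picard scheme of degree $pr$ of the smooth irreducible curves in $|L|$, for any $r \in \ZZ$. The morphism
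\[
\cJ^{pr} \to \cJ, \qquad \cF \mapsto \cF^{\otimes 2m} \otimes \omega_C^{\otimes -r},
\]
is finite of degree $(2m)^{2g}$, which is prime to $p$. By Theorem~\ref{thm:birational}, no smooth projective compactification of $\cJ^{pr}$ lifts mod $p^2$.
\end{example}

\begin{thebibliography}{SGA1}

\bibitem[AK80]{AK}
A.~Altman and S.~Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. \textbf{35} (1980), 50--112.

\bibitem[AZ17]{AZ}
P.~Achinger and M.~Zdanowicz, \emph{Non-liftable Calabi--Yau varieties in characteristic $p \geq 5$}, preprint, 2017.

\bibitem[Bea91]{Bea}
A.~Beauville, \emph{Syst\`emes hamiltoniens compl\`etement int\'egrables associ\'es aux surfaces K3}, Sympos. Math. XXXII, Academic Press, 1991, 25--31.

\bibitem[BT24]{BT}
L.~Brantner and L.~Taelman, \emph{Deformations and lifts of Calabi--Yau varieties in characteristic $p$}, arXiv:2407.09256.

\bibitem[Cha16]{Cha}
F.~Charles, \emph{Birational boundedness for holomorphic symplectic varieties, Zarhin's trick for K3 surfaces, and the Tate conjecture}, Ann. of Math. \textbf{184} (2016), 487--526.

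\bibitem[CR11]{CR}
A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

\bibitem[Del81]{Del}
P.~Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981, 58--79.

\bibitem[DI87]{DI}
P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987), 247--270.

\bibitem[Eke03]{Eke}
T.~Ekedahl, \emph{On non-liftable Calabi--Yau threefolds}, arXiv:math/0306435.

\bibitem[FL18]{FL}
L.~Fu and Z.~Li, \emph{Supersingular irreducible symplectic varieties}, arXiv:1808.05851.

\bibitem[Hir99]{Hir}
M.~Hirokado, \emph{A non-liftable Calabi--Yau threefold in characteristic $3$}, Tohoku Math. J. \textbf{51} (1999), 479--487.

\bibitem[HL10]{HL}
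D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second ed., Cambridge University Press, 2010.

\bibitem[Lan04]{Lan}
A.~Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. \textbf{124} (2004), 571--586.

\bibitem[Lie15]{Lie}
C.~Liedtke, \emph{Arithmetic moduli and lifting of Enriques surfaces}, J. Reine Angew. Math. \textbf{706} (2015), 35--65.

\bibitem[LO15]{LO}
M.~Lieblich and M.~Olsson, \emph{Fourier--Mukai partners of K3 surfaces in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 1001--1033.

\bibitem[LS14]{LS}
C.~Liedtke and M.~Satriano, \emph{On the birational nature of lifting}, Adv. Math. \textbf{254} (2014), 118--137.

\bibitem[Muk84]{Muk}
S.~Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. \textbf{77} (1984), 101--116.

\bibitem[Nik79]{Nik}
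V.~V.~Nikulin, \emph{Integer symmetric bilinear forms and some of their geometric applications}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 111--177.

\bibitem[Ogu79]{Ogu}
A.~Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque \textbf{64} (1979), 3--86.

\bibitem[Sch04]{Sch}
S.~Schr\"oer, \emph{Some Calabi--Yau threefolds with obstructed deformations over the Witt vectors}, Compos. Math. \textbf{140} (2004), 1579--1592.

\bibitem[SD74]{SD}
B.~Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. \textbf{96} (1974), 602--639.

\bibitem[SGA1]{SGA1}
A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Shi77]{Shi}
T.~Shioda, \emph{Some results on unirationality of algebraic surfaces}, Math. Ann. \textbf{230} (1977), 153--168.

\bibitem[Sri20]{Sri}
T.~K.~Srivastava, \emph{Pathologies of Hilbert scheme of points of supersingular Enriques surface}, arXiv:2010.08976.

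\bibitem[Yan19]{Yan}
Z.~Yang, \emph{On irreducible symplectic varieties of $\mathrm{K3}^{[n]}$-type in positive characteristic}, arXiv:1911.05653.

\bibitem[Yos01]{Yos1}
K.~Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. \textbf{321} (2001), 817--884.

\bibitem[Yos09]{Yos2}
K.~Yoshioka, \emph{Stability and the Fourier--Mukai transform. II}, Compos. Math. \textbf{145} (2009), 112--142.

\bibitem[Zda18]{Zda}
M.~Zdanowicz, \emph{Arithmetically rigid schemes via deformation theory of equivariant vector bundles}, arXiv preprint, 2018.

\bibitem[Zou26]{Zou}
H.~Zou, \emph{Quasi-$F$-split primitive symplectic varieties in positive characteristic}, arXiv:2609.35467.

\end{thebibliography}

\end{document}
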